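\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\ZZ{\mathbf Z}\def\QQ{\mathbf Q}\def\RR{\mathbf R}\def\CC{\mathbf C}
\def\AA{\mathbf A}\def\GG{\mathbf G}\def\LL{\mathbf L}\def\UU{\mathbf U}
\def\TT{\mathbf T}\def\SS{\mathbf S}\def\NN{\mathbf N}\def\HH{\mathbf H}
\def\fu{\mathfrak u}\def\fk{\mathfrak k}\def\fp{\mathfrak p}\def\fz{\mathfrak z}
\def\cG{\mathcal G}\def\cF{\mathcal F}\def\cN{\mathcal N}\def\cK{\mathcal K}
\def\la{\lambda}\def\vfi{\varphi}\def\Ga{\Gamma}\def\ga{\gamma}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\vol}{vol}

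\begin{document}

\title[Characters of connected algebraic groups]{Characters of arbitrary connected linear algebraic groups over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the characters, in the sense of Thoma, of the group of rational points of any connected linear algebraic group over a number field. Bekka and Francini did this for groups generated by their unipotent elements. In general, further characters occur; they are orbital integrals over compact groups. The proof has two main parts. One is the classification, with no entropy assumption, of the probability measures on an adelic solenoid which are invariant under the rational points of a reductive group. The other is character rigidity for the norm one group of a quaternion division algebra.
\end{abstract}

\maketitle

\section{Introduction}\label{S:Intro}

Let $\GG$ be a connected linear algebraic group over a number field $k$. Unless it is abelian, the countable group $G=\GG(k)$ is not of type I, and its irreducible unitary representations cannot be listed. Its finite factor representations are a more realistic target. Up to quasi-equivalence, they correspond to the characters of $G$, in the following sense.

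A \textbf{trace} on a group $G$ is a conjugation invariant function of positive type $\vfi$ with $\vfi(e)=1$. The traces form a compact convex set $\Tr(G)$. Its extreme points are the \textbf{characters} of $G$, and we write $\Char(G)$ for the set of characters. A character is \textbf{finite dimensional} if it is the normalized trace of a finite dimensional irreducible unitary representation.

Bekka \cite{Bek} treated the isotropic quasi-simple groups, after work of Kirillov, of Ov\v{c}innikov, and of Peterson and Thom \cite{PT}. Bekka and Francini \cite[Theorem 1.1]{BF} then determined $\Char(\GG(k))$ whenever $\GG(k)$ is generated by unipotent one-parameter subgroups. This hypothesis rules out central tori and anisotropic factors in a Levi subgroup. Since then, Bader, Boutonnet, Houdayer and Peterson \cite{BBHP} have covered the simply connected, absolutely almost simple groups of absolute rank at least $2$, isotropic or not. To our knowledge, the characters of groups as small as $SO_2(\QQ)\ltimes\QQ^2$ and $SO_3(\QQ)$ had not been determined. Our purpose is to remove the hypothesis of \cite{BF} altogether.

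\medskip
Restriction of scalars does not change the group $G$, so \emph{we regard $\GG$ as a group over $\QQ$}. Unless otherwise stated, vector spaces and algebraic groups are over $\QQ$, and an italic letter denotes the rational points of the group named by the same bold letter. Fix a Levi decomposition $\GG=\LL\ltimes\UU$, with $\LL$ connected reductive, and let $\fu$ be the Lie algebra of $U$.

By an \textbf{$\LL$-module} we mean a finite dimensional rational representation $V$ of $\LL$ over $\QQ$. Let $\AA$ be the ring of ad\`eles of $\QQ$ and $\mathbf e$ a non-trivial character of $\AA/\QQ$. Each element of the Pontrjagin dual $\widehat V$ has the form
$$\la(X)=\mathbf e(\langle a,X\rangle),\qquad a\in V^*\otimes\AA .$$
We call $a$ a \textbf{lift} of $\la$; it is unique modulo $V^*$. We say that $\la$ is \textbf{bounded} if it has a lift whose $L$-orbit is relatively compact in $V^*\otimes\AA$. Boundedness passes to submodules and to direct sums. Since $V$ is semi-simple, there is therefore, for each $\la\in\widehat V$, a largest submodule $B(\la)$ on which $\la$ is bounded. It contains the space $V^L$ of fixed vectors.

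To $\la\in\widehat\fu$ we attach the following objects:
\begin{itemize}
\item $\fk_\la$ is the largest $\Ad(G)$-invariant subspace of $\fu$ on which $\la$ is trivial;
\item $\fp_\la$ is the inverse image in $\fu$ of the largest submodule of the center of $\fu/\fk_\la$ on which $\la$ is bounded;
\item $L_\la$ is the kernel of the action of $L$ on $\fu/\fk_\la$.
\end{itemize}
For $\vfi\in\Char(L_\la)$, let $\Omega(\la,\vfi)$ be the closure of the $L$-orbit of $(\la|_{\fp_\la},\vfi)$ in $\widehat{\fp_\la}\times\Tr(L_\la)$. We will see that $\Omega(\la,\vfi)$ is a homogeneous space of a compact group and carries a unique $L$-invariant probability measure $m_{(\la,\vfi)}$.

\begin{theorem}\label{Main}
Let $G=LU$ be the group of rational points of a connected linear algebraic group over a number field. For $\la\in\widehat\fu$ and $\vfi\in\Char(L_\la)$, set
$$
\Phi_{(\la,\vfi)}(l\exp X)=\int_{\Omega(\la,\vfi)}\la'(X)\,\vfi'(l)\,dm_{(\la,\vfi)}(\la',\vfi')
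$$
for $l\in L_\la$ and $X\in\fp_\la$, and set $\Phi_{(\la,\vfi)}=0$ on the rest of $G$.
\begin{itemize}
\item[(i)] The characters of $G$ are exactly the functions $\Phi_{(\la,\vfi)}$.
\item[(ii)] We have $\Phi_{(\la_1,\vfi_1)}=\Phi_{(\la_2,\vfi_2)}$ if and only if $\fk_{\la_1}=\fk_{\la_2}$, $\fp_{\la_1}=\fp_{\la_2}$ and $\Omega(\la_1,\vfi_1)=\Omega(\la_2,\vfi_2)$.
\end{itemize}
\end{theorem}

The next two results describe the parameter $\vfi$. The first one is new for the groups $SL_1(D)$, where $D$ is a quaternion division algebra; the other cases are due to \cite{BBHP} and \cite{PT}.

\begin{theorem}\label{Simple}
Let $\SS$ be a simply connected, absolutely almost simple group over a number field $k$. Every character of $\SS(k)$ either vanishes outside the center or is finite dimensional. In each finite dimension, $\SS(k)$ has only finitely many classes of irreducible unitary representations.
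\end{theorem}

The group $L_\la$ has the form $N=\NN(\QQ)$ for a normal, possibly disconnected, $\QQ$-subgroup $\NN$ of $\LL$. Let $\overline\SS_1,\dots,\overline\SS_r$ be the $\QQ$-simple factors of the adjoint group of $\LL$. The image of $\NN$ in this adjoint group is $\prod_{i\in I}\overline\SS_i$ for some set $I$. For $J\subset I$, let $N_J$ be the group of elements of $N$ whose image in $\overline\SS_i$ is trivial for all $i\notin J$.

\begin{theorem}\label{Reductive}
Let $\NN$ be a normal $\QQ$-subgroup of a connected reductive group $\LL$, let $J\subset I$, and let $O$ be an $N$-orbit of finite dimensional characters of $N_J$. Then $O$ is finite, and the function $|O|^{-1}\sum_{\omega\in O}\omega$, extended by zero to $N$, is a character of $N$. Every character of $N$ arises from exactly one pair $(J,O)$.
\end{theorem}

Theorem~\ref{Reductive} relies on the Margulis--Platonov conjecture, whose proof over number fields is given in the recent preprint \cite{OAI}. Theorems~\ref{Main} and~\ref{Simple} do not depend on it.

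\medskip
Let us comment on the proofs. As in \cite{BF}, a character of $G$ gives an ergodic invariant measure on a solenoid. Ratner's theorem, which is used there, says nothing about tori. For these we use the theorem of Einsiedler and Lindenstrauss \cite{EL1} on measures of positive entropy, and we show by a Diophantine argument that measures of zero entropy are carried by bounded characters. The idea that many symmetries of small height force positive entropy comes from \cite{BL}, \cite{Lin} and \cite{EF}; see also the adelic theorems of \cite{EL2}.

For $SL_1(D)$, the results of \cite{BBHP} leave open the possibility of a character generating the hyperfinite II$_1$ factor. We exclude it by proving a spectral gap for representations in finite von Neumann algebras. The argument adapts the method of Sarnak and Xue \cite{SX}: a trace estimate at one place is played against high multiplicity at a second place. Related rigidity theorems without property (T) have been obtained by other methods, for characters of non-uniform lattices in \cite{DGGHL} and for stabilizers of actions of lattices in \cite{MY}.

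\begin{remark}
(i) Suppose that $G$ is generated by unipotent one-parameter subgroups. Then a relatively compact orbit in $V^*\otimes\AA$ is a fixed point, and $L$ is the product of $L_\la$ and its centralizer. So $\Omega(\la,\vfi)$ is a point, and Theorem~\ref{Main}(i) becomes the formula of \cite{BF}.

(ii) Two features of that case fail in general. A character need not be the product of a function on $L_\la$ and a function on $\fp_\la$, and it does not determine the closure of the orbit of $\la$ in $\widehat\fu$. See Section~\ref{S:Examples}.

(iii) We do not treat global fields of positive characteristic.
\end{remark}

Section~\ref{S:Prelim} collects general facts on traces. Invariant measures on solenoids are classified in Section~\ref{S:Solenoids}. Theorems~\ref{Simple}, \ref{Reductive} and~\ref{Main} are proved in Sections~\ref{S:Simple}, \ref{S:Reductive} and~\ref{S:Proof}, respectively. Section~\ref{S:Examples} contains examples.

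\section{Invariant traces and almost periodic points}\label{S:Prelim}

Throughout, an \emph{ergodic measure} is an invariant ergodic probability measure.

\subsection{Invariant traces}
Let $N$ be a normal subgroup of a countable group $G$. We use the following facts, which go back to Thoma \cite{Tho}; see \cite[\S2]{BF}.
\begin{itemize}
\item[(T1)] A trace on $N$ is the barycenter of a unique probability measure on $\Char(N)$. It is an extreme point of the set of $G$-invariant traces if and only if this measure is ergodic under $G$.
\item[(T2)] The restriction to $N$ of a character of $G$ is such an extreme point. A $G$-invariant trace on $N$, extended by zero, is a trace on $G$.
\item[(T3)] The characters of a direct product of two groups are the products of characters of the factors.
\end{itemize}
If $\pi$ is the GNS representation of $\vfi\in\Tr(G)$, then $\vfi$ extends to a faithful normal trace on $\pi(G)''$, and $\vfi$ is a character if and only if $\pi(G)''$ is a factor.

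Let $\Phi\in\Tr(G)$. We call $g\in G$ \textbf{negligible} for $\Phi$ if there are convex combinations $x\in\CC[G]$ of conjugates of $g$ with $\Phi(x^*x)$ arbitrarily small. The next lemma is a variant of \cite[Lemma 2.6]{BF}.

\begin{lemma}\label{Negl}
\begin{itemize}
\item[(i)] Let $\psi\in\Tr(G)$ be such that $C\Phi-\psi$ is of positive type for some $C>0$. If $g$ is negligible for $\Phi$, then $\psi(g)=0$.
\item[(ii)] If $g$ has conjugates $g_1,g_2,\dots$ with $\Phi(g_m^{-1}g_n)=0$ for $m\ne n$, then $g$ is negligible for $\Phi$.
\end{itemize}
\end{lemma}
\begin{proof}
For $x$ as above, $|\psi(g)|^2=|\psi(x)|^2\le\psi(x^*x)\le C\Phi(x^*x)$. In (ii), the average $x$ of $g_1,\dots,g_n$ satisfies $\Phi(x^*x)=1/n$.
\end{proof}

\subsection{Almost periodic points}\label{SS:AP}
Let a countable group $L$ act on a compact metrizable space $Y$. A point $y$ is \textbf{almost periodic} if the orbit map $l\mapsto ly$ is the composition of a homomorphism with dense image from $L$ to a compact group $K$ and a continuous map $f:K\to Y$. This property passes to pairs of points and to images under continuous equivariant maps.

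The closed equivalence relation on $K$ defined by $f$ is invariant under left translation by $L$, hence by $K$. So $\overline{Ly}=f(K)$ is a homogeneous space of $K$. In particular, it carries a unique $L$-invariant probability measure, which is ergodic and has full support.

We also recall that, for any ergodic measure on $Y$, the orbit closure of almost every point equals the support of the measure.

\subsection{Zariski density}
If $\LL$ is a connected linear algebraic group, every subgroup of finite index of $L$ is Zariski dense in $\LL$. Consequently:
\begin{itemize}
\item[(Z)] a point of an $\LL$-variety whose $L$-orbit is finite is fixed by $\LL$.
\end{itemize}

\begin{lemma}\label{Subspace}
Let $V$ be an $\LL$-module, $\mu$ an ergodic measure on $\widehat V$, and $\la\mapsto W(\la)$ a measurable $L$-equivariant map from $\widehat V$ to the set of subspaces of $V$. Then $W(\la)$ is almost everywhere equal to a fixed submodule.
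\end{lemma}
\begin{proof}
The set of subspaces is countable, so the image of $\mu$ is carried by one finite orbit. Apply (Z).
\end{proof}

\section{Invariant probability measures on solenoids}\label{S:Solenoids}

We write $\widehat\mu(X)=\int\la(X)\,d\mu(\la)$ for a measure $\mu$ on $\widehat V$ and $X\in V$. This section is devoted to the following result.

\begin{theorem}\label{Solenoid}
Let $\LL$ be a connected reductive group, $V$ an $\LL$-module and $\mu$ a measure on $\widehat V$ which is ergodic under $L$. There is a submodule $P$ such that $B(\la)=P$ for almost every $\la$ and $\widehat\mu=0$ on $V\setminus P$.
\end{theorem}

Thus $\mu$ is invariant under translation by the subsolenoid $P^\perp$. By Lemma~\ref{Bounded}(i) below, its image in $\widehat P$ is the invariant measure on the orbit closure of a bounded character.

\subsection{Relatively compact orbits}

\begin{lemma}\label{Bounded}
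Let $\Ga$ be a subgroup of $GL_d(\QQ)$.
\begin{itemize}
\item[(i)] If the orbit of $a\in\AA^d$ is relatively compact, then $a$ is an almost periodic point of $\overline{\Ga a}$. So a bounded character is almost periodic, and its orbit closure consists of bounded characters.
\item[(ii)] If $\nu$ is a $\Ga$-ergodic measure on $\AA^d$, then almost every orbit is relatively compact.
\end{itemize}
\end{lemma}
\begin{proof}
(i) For each place $v$, the group $\Ga$ acts on the span of $\Ga a_v$ through a group with compact closure $K_v$. Let $K$ be the closure of the image of $\Ga$ in $\prod_vK_v$. The map $\kappa\mapsto\kappa a$ is continuous on $K$ for the product topology of $\prod_v\QQ_v^d$. It takes its values in the compact set $\overline{\Ga a}$, on which the product topology and the adelic topology agree.

(ii) Let $\nu_v$ be the image of $\nu$ in $\QQ_v^d$ and $W_v$ the span of its support. Suppose that $\Ga$ is unbounded on $W_v$. Then there are $g_n\in\Ga$ and scalars $c_n\to\infty$ such that $c_n^{-1}g_n$ tends to some $h\neq0$ in $\mathrm{End}(W_v)$. So $g_nx\to\infty$ for all $x$ in the set $W_v\setminus\ker h$, which has positive measure. This contradicts the invariance of $\nu_v$. Hence the image of $\Ga$ in $GL(W_v)$ has compact closure $K_v$. By ergodicity, $\nu_v$ is the invariant measure on a single $K_v$-orbit $O_v$.

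For all but finitely many primes $v$, we have $\nu_v(\ZZ_v^d)>1-1/d$. Fix such a prime. By Nakayama's lemma, the $\ZZ_v$-span $M$ of $O_v$ is generated by $d$ elements $x_1,\dots,x_d$ of $O_v$. For each $i$, the set of $\kappa\in K_v$ with $\kappa x_i\notin\ZZ_v^d$ has Haar measure less than $1/d$. So some $\kappa$ maps all the $x_i$ into $\ZZ_v^d$, and $M=\kappa M\subset\ZZ_v^d$. Therefore $\prod_vO_v$ is a compact invariant subset of $\AA^d$ of full measure.
\end{proof}

\subsection{Measures of zero entropy}
Let $F$ be a number field, with absolute values normalized so that the product formula holds. For $y\in\AA_F$, set
$$\hgt(y)=\prod_w\max(1,|y|_w).$$
We have $\hgt(yz)\le\hgt(y)\hgt(z)$ and $\hgt(y\pm z)\le2^{[F:\QQ]}\hgt(y)\hgt(z)$. For $c\in F^\times$ and every place $w$,
\begin{equation}\label{Liouville}
\hgt(c^{-1})=\hgt(c)\qquad\text{and}\qquad \hgt(c)^{-1}\le|c|_w\le\hgt(c).
\end{equation}
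Call a subgroup $\Ga$ of $F^\times$ \textbf{large} if there is $\delta>0$ such that, for all sufficiently large $R$, it has at least $R^\delta$ elements of height at most $R$.

\begin{proposition}\label{ZeroEntropy}
Let $\Ga\subset F^\times$ be large and let $\mu$ be a $\Ga$-ergodic measure on $\AA_F/F$. Assume that $h_\mu(t)=0$ for some $t\in\Ga$ of infinite order. Then almost every point has a lift to $\AA_F$ whose $\Ga$-orbit is relatively compact.
\end{proposition}
\begin{proof}
By Kronecker's theorem, $\theta:=|t|_w>1$ for some place $w$. Choose a compact neighbourhood $C$ of $0$ in $\AA_F$ on which $\hgt=1$ and such that $(tC-C)\cap F=\{0\}$. Set $C_n=\{b\in C\mid |b|_w\le\theta^{-n}\}$.

\smallskip
$\bullet$ \emph{First step.} For almost every $x$, we have $\mu(x+C_n)\ge e^{-o(n)}$.

Take a finite Borel partition $\mathcal P$ such that two points of the same atom always differ by an element of the image of $C$. Let $\mathcal P_n=\bigvee_{j=0}^nt^{-j}\mathcal P$. If $x'$ lies in the atom $\mathcal P_n(x)$, then $t^j(x'-x)$ has a lift $b_j\in C$ for $0\le j\le n$. Since $tb_j-b_{j+1}\in(tC-C)\cap F$, we get $b_n=t^nb_0$, so $b_0\in C_n$. Thus $\mathcal P_n(x)\subset x+C_n$.

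By the Shannon--McMillan--Breiman theorem, $-\frac1n\log\mu(\mathcal P_n(x))$ converges almost everywhere to a non-negative function whose integral is $h_\mu(t,\mathcal P)=0$. This proves the claim.

\smallskip
$\bullet$ \emph{Second step.} Every $x$ as in the first step has a lift $y$ with $y_w=0$.

As $\Ga$ is large, it has more than $1/\mu(x+C_n)$ elements $\ga$ of height at most $e^{o(n)}$. The sets $\ga(x+C_n)$ all have the same measure, so two of them meet. Say $\ga(x+b)=\ga'(x+b')$, with $\ga\ne\ga'$ and $b,b'\in C_n$. Since $\AA_F/F$ is a vector space over $F$, the ad\`ele
$$y_n=(\ga-\ga')^{-1}(\ga'b'-\ga b)$$
is a lift of $x$. By \eqref{Liouville},
$$\hgt(y_n)\le e^{o(n)}\qquad\text{and}\qquad|y_n|_w\le e^{o(n)}\theta^{-n}.$$
The element $y_{n+1}-y_n$ of $F$ satisfies the same two bounds. By \eqref{Liouville} again, it is zero for large $n$. So $y_n$ is eventually equal to a fixed lift $y$, and $|y|_w=0$.

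\smallskip
$\bullet$ \emph{Third step.} A lift with $y_w=0$ is unique. So $x\mapsto y$ is an equivariant Borel map, defined on a $\sigma$-compact set of full measure. It remains to apply Lemma~\ref{Bounded}(ii) to the image of $\mu$ in $\AA_F=F\otimes\AA$.
\end{proof}

\subsection{Tori}\label{SS:Tori}
Let $\TT$ be a torus. Fix a prime $p$ which splits completely in the splitting field $E$ of $\TT$. For a $\TT$-module $V$ and $\la\in\widehat V$ with lift $a$, set
$$R(\la)=\{X\in V\mid\langle a_p,X\rangle\in\QQ\}.$$
This subspace is independent of the lift, and it depends measurably and $GL(V)$-equivariantly on $\la$. A subspace $W$ lies in $R(\la)$ if and only if $\la|_W$ has a lift whose $p$-component is zero. Such a lift is unique.

Let $W$ be a non-trivial irreducible $\TT$-module. The algebra spanned by $T$ in $\mathrm{End}(W)$ is a number field $F$, and we may identify $W$ with $F$. The trace form then identifies $\widehat W$ with $\AA_F/F$. Let $\Ga$ be the image of $T$ in $F^\times$.

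\begin{lemma}\label{Large}
The group $\Ga$ is large and contains two multiplicatively independent elements. Every $\la\in\widehat W$ which is bounded for $T$ satisfies $R(\la)=W$.
\end{lemma}
\begin{proof}
The torus $\TT$ is a quotient of $\TT'=(R_{E/\QQ}\GG_m)^n$ for some $n$. We obtain a non-trivial homomorphism $\chi:\TT'\to R_{F/\QQ}\GG_m$ with $\chi(T')\subset\Ga$. Now $\TT'$ is open in an affine space. Restricting $\chi$ to a suitable rational line, we find a non-constant $f\in F(s)$ with $f(m)\in\Ga$ for all large integers $m$. As $\hgt(f(m))\le m^{O(1)}$ and the fibers of $f$ have bounded size, $\Ga$ is large. A subgroup of $F^\times$ of rank at most $1$ lies in a group of $S$-units, so it is virtually cyclic and is not large.

The torus $\TT'$ splits over $\QQ_p$. So, for each place $w$ above $p$, the non-trivial homomorphism $\TT'(\QQ_p)\to F_w^\times$ given by $\chi$ is unbounded. Since $T'$ is dense in $\TT'(\QQ_p)$, the group $\Ga$ is unbounded in $F_w$. Hence an ad\`ele with relatively compact $\Ga$-orbit vanishes at all places above $p$.
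\end{proof}

We need the following theorem of Einsiedler and Lindenstrauss.

\begin{theorem}[{\cite[Theorem 1.3]{EL1}}]\label{EL}
Let $\Delta\cong\ZZ^d$, $d\ge2$, act by automorphisms on a solenoid $Y$, with no virtually cyclic factor, and let $\nu$ be a $\Delta$-ergodic measure on $Y$. Then $\nu$ is the average of finitely many measures $\nu_j$, which are permuted by $\Delta$ and are ergodic under a subgroup $\Lambda$ of finite index. Moreover, each $\nu_j$ is invariant under translation by a closed $\Lambda$-invariant subgroup $Y_j$, and every element of $\Lambda$ has zero entropy for the image of $\nu_j$ in $Y/Y_j$.
\end{theorem}

\begin{proposition}\label{Torus}
Let $V$ be a $\TT$-module, $\mu$ a $T$-ergodic measure on $\widehat V$, and $X\in V$ with $\widehat\mu(X)\ne0$. Then, for almost every $\la$, we have $tX-X\in R(\la)$ for all $t\in T$.
\end{proposition}
\begin{proof}
Write $X=X_0+X_1$, with $X_0\in V^T$ and $X_1$ in the invariant complement of $V^T$. By ergodicity, $\la(X_0)$ is almost everywhere constant, so $\widehat\mu(X_1)\ne0$. We may therefore replace $X$ by $X_1$ and $V$ by the submodule generated by $X_1$, which we assume to be non-zero. Then $V=F_1\oplus\dots\oplus F_s$ is a sum of non-trivial irreducible modules. We must show that $R(\la)=V$ almost everywhere.

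\smallskip
$\bullet$ \emph{First step.} There is a Zariski dense subgroup $\Delta\cong\ZZ^d$ of $T$ whose image in each $F_i^\times$ has rank at least $2$.

Choose a finitely generated subgroup of $T$ whose Zariski closure $\TT_1$ has maximal dimension. The image of $T$ in $\TT/\TT_1$ is a torsion group of rational matrices, hence is finite. It is also Zariski dense, so $\TT_1=\TT$. Now add finitely many generators, using Lemma~\ref{Large}, and pass to a torsion-free subgroup of finite index.

A non-zero $\Delta$-invariant subgroup of $V$ projects non-trivially to some $F_i$. So the action of $\Delta$ on $\widehat V$ has no virtually cyclic factor.

\smallskip
$\bullet$ \emph{Second step.} We have $h_\mu(t)=0$ for all $t\in\Delta$.

Let $\nu$ be a $\Delta$-ergodic component of $\mu$ with $\widehat\nu(X)\ne0$, and apply Theorem~\ref{EL}. For some $j$ we have $\widehat{\nu_j}(X)\ne0$, so $X$ lies in the annihilator $M\subset V$ of $Y_j$. The group $M$ is invariant under the Zariski dense group $\Lambda$, so it spans $V$. Therefore $\widehat V$ is the inverse limit of the duals of the groups $\frac1{n!}M$. Each of these is a finite-to-one extension of $\widehat M=\widehat V/Y_j$. Hence $\nu_j$ has zero entropy for all elements of $\Lambda$. By ergodicity, $\Delta$ permutes the $\nu_i$ transitively. So $h_\nu(t)=0$ for all $t\in\Lambda$, and then for all $t\in\Delta$.

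The $\Delta$-ergodic components with this last property thus form a set of positive measure. This set is $T$-invariant, because $T$ is abelian, so it has full measure. The claim follows by integration.

\smallskip
$\bullet$ \emph{Third step.} By the second step and Lemma~\ref{Large}, Proposition~\ref{ZeroEntropy} applies to the image of $\mu$ in each $\widehat{F_i}$. So $\la|_{F_i}$ is almost surely bounded for $T$, and Lemma~\ref{Large} gives $F_i\subset R(\la)$.
\end{proof}

\subsection{Reductive groups}
Let $\TT$ be a maximal torus of $\LL$ defined over $\QQ$, and choose $p$ as in Subsection~\ref{SS:Tori}. The same prime serves for all the tori $l\TT l^{-1}$, $l\in L$. These tori generate $\LL$, since they generate a closed normal subgroup containing a maximal torus.

\begin{proof}[Proof of Theorem~\ref{Solenoid}]
The bounded characters of a module form an invariant $\sigma$-compact set. So, by Lemma~\ref{Subspace}, there are submodules $P$ and $R$ with $B(\la)=P$ and $R(\la)=R$ almost everywhere. The map which sends $\la$ to the lift of $\la|_R$ with zero $p$-component is Borel and equivariant. By Lemma~\ref{Bounded}(ii), $\la|_R$ is almost surely bounded. Thus $R\subset P$.

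Suppose that $\widehat\mu(X)\ne0$, and let $l\in L$. Among the ergodic components $\nu$ of $\mu$ under $lTl^{-1}$, those with $\widehat\nu(X)\ne0$ have positive measure. By Proposition~\ref{Torus}, the image of $X$ in $V/R$ is fixed by $l\TT l^{-1}$. So it is fixed by $\LL$. By semi-simplicity, $X\in R+V^L\subset P$.
\end{proof}

\begin{lemma}\label{AllBounded}
If every character of an $\LL$-module $V$ is bounded, then $\LL$ acts trivially on $V$.
\end{lemma}
\begin{proof}
Otherwise $V$ contains a non-trivial irreducible $\TT$-module $W$, and every character of $W$ is bounded for $T$. By Lemma~\ref{Large}, $R(\la)=W$ for all $\la\in\widehat W$. This is false when a lift of $\la$ has $a_p\notin W^*$.
\end{proof}

\section{Characters of simple groups}\label{S:Simple}

\subsection{A lower bound for multiplicities}
Let $F$ be a non-archimedean local field of characteristic zero, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field of order $q$. Let $K_m$ be the kernel of $SL_2(\mathcal O)\to SL_2(\mathcal O/\varpi^m)$.

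\begin{lemma}\label{Growth}
Let $\cN\ne0$ be a von Neumann algebra with a faithful normal semifinite trace $\tr$. Let $\Pi:SL_2(F)\to U(\cN)$ be a continuous representation without non-zero invariant vectors, and let $E_m$ be the projection onto the $K_m$-invariant vectors. There is $c>0$ such that $\tr(E_m)\ge cq^{m/2}$ for all large $m$.
\end{lemma}
\begin{proof}
Let $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, and let $\chi$ be a character of $F$ which is trivial on $\mathcal O$ but not on $\varpi^{-1}\mathcal O$. There is a projection valued measure $\mathcal E$ on $F$ with
$$\Pi(u(x))=\int_F\chi(xy)\,d\mathcal E(y).$$
A vector fixed by $u(F)$ is fixed by $SL_2(F)$ (see \cite[\S1.4]{BHV}), so $\mathcal E(\{0\})=0$. Fix $j\ge1$ with $E_j\ne0$. The group $A=\{s^2\mid s\in1+\varpi^j\mathcal O\}$ is open in $F^\times$, so it has a coset $Y$ with $\mathcal E(Y)E_j\ne0$. Let $r\ne0$ be the support projection of $E_j\mathcal E(Y)E_j$.

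For large $n$, the set $Y$ is a disjoint union of $\vol(Y)q^n$ cosets $Y_i$ of $\varpi^n\mathcal O$, and $A$ permutes them transitively. For $s\in1+\varpi^j\mathcal O$, the matrix $\mathrm{diag}(s,s^{-1})$ lies in $K_j$ and conjugates $\mathcal E(Y_i)$ to $\mathcal E(s^{-2}Y_i)$. So the operators $E_j\mathcal E(Y_i)E_j$ are all equal, and each has support $r$. By polar decomposition, the range projection $r_i$ of $\mathcal E(Y_i)E_j$ is equivalent to $r$ in $\cN$. The $r_i$ are pairwise orthogonal.

Finally, $\mathcal E(Y_i)$ is an average of scalar multiples of the operators $\Pi(u(x))$ with $x\in\varpi^{-n}\mathcal O$. For such $x$, we have $u(x)^{-1}K_{j+2n}u(x)\subset K_j$. Hence $r_i\le E_{j+2n}$, and
$$\tr(E_{j+2n})\ge\vol(Y)\,q^n\tr(r).$$
Since $E_m$ increases with $m$, the lemma follows.
\end{proof}

\subsection{A spectral gap for quaternion groups}

\begin{theorem}\label{Gap}
Let $D$ be a quaternion division algebra over a number field $k$, and let $\Ga=SL_1(D)$. Let $M$ be a von Neumann algebra with a faithful normal tracial state $\tau$, and let $\sigma:\Ga\to U(M)$ be a homomorphism. If the representation $\sigma$ on $L^2(M)$ has almost invariant vectors, then it has a non-zero invariant vector.
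\end{theorem}
\begin{proof}
Let $\cG$ be the restricted product of the groups $\cG_v=SL_2(k_v)$ over the places $v$ at which $D$ splits. The omitted local groups are compact, so $\Ga$ is a cocompact lattice in $\cG$. Let $\cF$ be a relatively compact Borel fundamental domain for $\cG/\Ga$, and normalize the Haar measure by $\vol(\cF)=1$. A \emph{density} will mean a bounded, compactly supported probability density.

Let $\Pi_1$ be the representation of $\cG$ on $L^2(\cG/\Ga)$, and let $v$ be a finite place at which $D$ splits. The group $\cG_v$ does not have almost invariant vectors in the orthogonal complement $L^2_0$ of the constants. This is strong approximation combined with property $(\tau)$ \cite{Clo}, which in our case follows from the theorems of Jacquet--Langlands and Gelbart--Jacquet. So there is a density $a_v=b_v*b_v$ on $\cG_v$, with $b_v$ symmetric, such that $\Pi_1(a_v)$ has norm $\rho_v<1$ on $L^2_0$ (see \cite[\S G.4]{BHV}).

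Let $\Pi$ be the representation of $\cG$ induced by $\sigma$. It acts on $L^2(\cF)\otimes L^2(M)$ and commutes with $1\otimes M'$. So it takes its values in
$$\cN=\mathcal B(L^2(\cF))\,\overline\otimes\,M .$$
Let $\tr$ be the tensor product of the usual trace with $\tau$, and write $\|x\|_2^2=\tr(x^*x)$.

\smallskip
$\bullet$ \emph{First step.} For every density $f$ on $\cG$ and every $n\ge0$,
\begin{equation}\label{TraceBound}
\|\Pi(a_v)^n\Pi(f)\|_2^2\le1+C\rho_v^{2n}\|f\|_\infty,
\end{equation}
where $C$ depends only on a compact set containing the support of $f$.

The operator $\Pi(f)$ has the $M$-valued kernel $\sum_{\ga\in\Ga}f(x\ga y^{-1})\sigma(\ga)$ on $\cF\times\cF$. Since $f\ge0$ and each $\sigma(\ga)$ has norm $1$ in $L^2(M)$,
$$\|\Pi(f)\|_2^2\le\iint_{\cF\times\cF}\Big(\sum_{\ga}f(x\ga y^{-1})\Big)^2dx\,dy=\|\Pi_1(f)\|_{\rm HS}^2 .$$
Apply this to the density $a_v^{*n}*f$, and split $L^2(\cG/\Ga)$ as $\CC\oplus L^2_0$. The left side of \eqref{TraceBound} is then at most $1+\rho_v^{2n}\|\Pi_1(f)\|^2_{\rm HS}$. The kernel of $\Pi_1(f)$ has integral $1$ and is bounded by $C\|f\|_\infty$. This proves \eqref{TraceBound}.

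\smallskip
Fix two distinct finite places $v,w$ at which $D$ splits. Let $Q\in\cN$ be the projection onto the $\cG_w$-invariant vectors. It commutes with $\Pi(\cG)$.

\smallskip
$\bullet$ \emph{Second step.} The group $\cG$ acts trivially on the range of $Q$.

We have $Q=Q\Pi(a_w)^n$. Letting $n\to\infty$ in \eqref{TraceBound} for the place $w$, we get $\|Q\Pi(f)\|_2\le1$ for all densities $f$. Let $f$ run through an approximate identity. Lower semicontinuity gives $\tr(Q)\le1$.

So $g\mapsto\tr(Q\Pi(g))$ is a continuous class function on $\cG$. If $u$ is a unipotent element of one of the factors of $\cG$, then $e$ lies in the closure of its conjugacy class. Hence $\tr(Q\Pi(u))=\tr(Q)$, that is, $\|Q\Pi(u)-Q\|_2=0$. These elements $u$ generate a dense subgroup of $\cG$, and the claim follows.

\smallskip
We use the notation $q$, $K_m$, $E_m$ of Lemma~\ref{Growth} for the field $k_w$. Choose an integer $s\ge1$ with $\rho_v^{2s}q^3\le1$, and then $0<\beta<1$ with $\beta^{2s}q^{1/2}>1$. Let $R$ be the spectral projection of the positive contraction $\Pi(a_v)$ for the interval $[\beta,1]$.

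\smallskip
$\bullet$ \emph{Third step.} We have $R\le Q$.

Suppose that $R'=R(1-Q)$ is non-zero. There is a density $f'$ on the restricted product of the factors other than $\cG_w$ such that $R'\Pi(f')\ne0$. The positive operator $x=R'\Pi(f')\Pi(f')^*R'$ commutes with $\Pi(\cG_w)$. Choose a spectral projection $r\ne0$ of $x$ and $\varepsilon>0$ with $\varepsilon r\le x$. Then $r$ commutes with $\Pi(\cG_w)$ and $r\le1-Q$. Lemma~\ref{Growth}, applied in $r\cN r$, gives $\tr(rE_m)\ge cq^{m/2}$ for large $m$.

Let $f_m=f'\otimes\vol(K_m)^{-1}\mathbf 1_{K_m}$. These densities are supported in a fixed compact set, and $\|f_m\|_\infty=O(q^{3m})$. By \eqref{TraceBound} with $n=sm$,
$$
\varepsilon c\,q^{m/2}\le\tr(xE_m)=\|R'\Pi(f_m)\|_2^2\le\beta^{-2sm}\|\Pi(a_v)^{sm}\Pi(f_m)\|_2^2=O(\beta^{-2sm}).
$$
This contradicts the choice of $\beta$.

\smallskip
$\bullet$ \emph{Fourth step.} If $\sigma$ has almost invariant vectors, then so does $\Pi$, since $\Ga$ is a lattice. Then $R\ne0$, so $Q\ne0$, and $\Pi$ has a non-zero $\cG$-invariant vector. Hence $\sigma$ has a non-zero invariant vector (see \cite[Appendices E and F]{BHV} for these properties of induction).
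\end{proof}

\subsection{Proof of Theorem~\ref{Simple}}
The group $\Ga=\SS(k)$ is an arithmetic group of product type in the sense of \cite{BBHP}, where infinitely many primes may be inverted. Its amenable radical is its center, because a non-central normal subgroup is Zariski dense and so contains a non-abelian free group. Theorem~A of \cite{BBHP} gives the following two statements.
\begin{itemize}
\item If a character of $\Ga$ does not vanish outside the center, and $\pi$ is its GNS representation, then $\pi\otimes\overline\pi$ has almost invariant vectors.
\item If $\SS(k_v)$ is non-compact and has property (T) for some place $v$, then both assertions of Theorem~\ref{Simple} hold.
\end{itemize}
The second statement settles the case of absolute rank at least $2$. By \cite{PT}, every non-trivial character of $SL_2(k)$ vanishes outside the center. We are left with $\Ga=SL_1(D)$, as in Theorem~\ref{Gap}.

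Let $\pi$ be as in the first statement and $M=\pi(\Ga)''$. The representation $\pi\otimes\overline\pi$ acts on $L^2(M\overline\otimes\overline M)$, so it has a non-zero invariant vector by Theorem~\ref{Gap}. Therefore $\pi$ has a non-zero finite dimensional subrepresentation. As $M$ is a factor, it is finite dimensional.

Suppose finally that $\rho_1,\rho_2,\dots$ are pairwise inequivalent irreducible unitary representations on $\CC^n$. Passing to a subsequence, we may assume that they converge pointwise. The representation $\bigoplus_j\rho_j\otimes\overline{\rho_{j+1}}$ takes its values in the finite von Neumann algebra $\prod_jM_{n^2}(\CC)$. The identity matrices in the summands $\CC^n\otimes\overline{\CC^n}$ are almost invariant. By Schur's lemma there is no non-zero invariant vector. This contradicts Theorem~\ref{Gap}. \qed

\section{Characters of reductive groups}\label{S:Reductive}

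Let $\NN\subset\LL$, $I$ and $N_J$ be as in Theorem~\ref{Reductive}. Let $\SS_i$ be the simply connected cover of $\overline\SS_i$. Then $\SS_i(\QQ)=\SS_i'(k_i)$ for a simply connected, absolutely almost simple group $\SS'_i$ over a number field $k_i$. For $J\subset I$, write $\SS_J$ and $\overline\SS_J$ for the products over $J$. Let $\Ga_i$ and $\Ga_J$ be the images of $\SS_i(\QQ)$ and $\SS_J(\QQ)$ in $L$. They are normal in $L$, and $\Ga_J\subset N_J$.

Given $J$, we write $\overline g$ for the image of $g\in L$ in $\overline\SS_J(\QQ)$. Each $s\in\overline\SS_J(\QQ)$ defines a $\QQ$-automorphism $\alpha_s$ of $\LL$ and of $\SS_J$. The commutator map of $\SS_J$ factors through a $\QQ$-morphism
$$\{\cdot,\cdot\}:\overline\SS_J\times\overline\SS_J\to\SS_J .$$
Computing over $\overline\QQ$, we see that
\begin{equation}\label{Comm}
\alpha_s(g)=\{s,\overline g\}\,g\in\Ga_J\,g\quad(g\in L),\qquad lgl^{-1}=\alpha_{\overline l}(g)\quad(l\in L,\ g\in N_J).
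\end{equation}
In particular, $\alpha_s$ preserves $N$, $N_J$ and $\Ga_J$.

We will use the following observation twice. If $g\in N$ has a non-trivial image in $\overline\SS_i$, then by (Z) it has $\Ga_i$-conjugates $g_1,g_2,\dots$ with pairwise distinct images in $\overline\SS_i$. For $m\neq n$, the element $g_m^{-1}g_n$ lies in $\Ga_i$ and is not central there. By Lemma~\ref{Negl}:
\begin{itemize}
\item[$(*)$] if a trace on $N$ vanishes on the non-central elements of $\Ga_i$ for all $i\in I\setminus J$, then every element of $N\setminus N_J$ is negligible for it.
\end{itemize}

\subsection{Almost periodicity}

\begin{proposition}\label{AlmostPeriodic}
Let $\vfi\in\Char(N)$, with GNS representation $\pi$.
\begin{itemize}
\item[(i)] There is $J\subset I$ such that $\vfi$ vanishes outside $N_J$ and $\pi(\Ga_J)$ spans a finite dimensional algebra.
\item[(ii)] The point $\vfi$ of $\Tr(N)$ is almost periodic under $L$, and its orbit closure lies in $\Char(N)$.
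\end{itemize}
\end{proposition}
\begin{proof}
(i) Let $i\in I$. By (T1) and (T2), $\vfi|_{\Ga_i}$ is the barycenter of an ergodic measure on $\Char(\Ga_i)$. By Theorem~\ref{Simple}, this measure is carried either by the characters which vanish outside the center, or by the finitely many characters of some fixed finite dimension. Let $J$ be the set of $i$ for which the second case occurs. The trace of $\pi(N)''$ is faithful, so $\pi(\Ga_i)$ spans a finite dimensional algebra for $i\in J$. These algebras commute with each other. Together with $(*)$, this proves (i).

(ii) Let $\mathcal I\subset\CC[\Ga_J]$ be the common kernel of the irreducible unitary representations of $\Ga_J$ of dimension at most $d$, where $d$ is so large that $\pi(\mathcal I)=0$. The ideal $\mathcal I$ is invariant under all automorphisms of $\Ga_J$, and it has finite codimension by Theorem~\ref{Simple}. Let $A$ be the quotient of $C^*(N)$ by the closed ideal generated by $\mathcal I$. Then $\vfi$ is a factorial tracial state of $A$, and the $\alpha_s$ act on $A$.

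The image $A_0$ of $\CC[\Ga_J]$ in $A$ is finite dimensional. By \eqref{Comm}, the subspaces $A_0g$, for $g\in N$, are invariant under the $\alpha_s$, and they span a dense subspace of $A$. So the closure $K$ of $\{\alpha_s\}$ for pointwise norm convergence is a compact group of automorphisms of $A$. The map $\alpha\mapsto\vfi\circ\alpha^{-1}$ from $K$ to $\Tr(N)$ is continuous. Its values are factorial, hence are characters. Since $\vfi$ vanishes outside $N_J$, formula \eqref{Comm} gives $\vfi(l^{-1}gl)=\vfi(\alpha_{\overline l}^{-1}(g))$ for all $l\in L$ and $g\in N$. This proves (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{Reductive}}\label{SS:MP}
This subsection is not used in the proof of Theorem~\ref{Main}. Let $\SS$ be simply connected and absolutely almost simple over a number field $k$. Let $\cK$ be the compact group $\prod_v\SS(k_v)$, where $v$ runs over the finitely many places at which $\SS$ is anisotropic. The image of $\SS(k)$ is dense in $\cK$, by weak approximation. We quote two results.
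\begin{itemize}
\item (Superrigidity, \cite[Chap.~VIII, Theorem B]{Mar}.) Every homomorphism $\SS(k)\to GL_n(\CC)$ is the product of an algebraic representation of $R_{k/\QQ}\SS$ and a homomorphism with finite image which commutes with it.
\item (Margulis--Platonov conjecture, \cite{OAI}; see \cite[Chap.~9]{PR} for earlier cases.) Every non-central normal subgroup of $\SS(k)$ is the inverse image of an open normal subgroup of the product of the non-archimedean factors of $\cK$.
\end{itemize}
For a unitary representation, the algebraic factor is bounded on the dense subgroup $\SS(k)$ of $\SS(k\otimes\RR)$, so it is trivial on the non-compact factors. It follows that \emph{every finite dimensional unitary representation of $\SS(k)$ comes from a continuous representation of $\cK$.}

\begin{lemma}\label{FinDim}
Let $\omega\in\Char(N_J)$, with GNS representation $\pi$. If $\pi(\Ga_J)$ spans a finite dimensional algebra $A_0$, then $\omega$ is finite dimensional and its $L$-orbit is finite.
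\end{lemma}
\begin{proof}
Let $\cK$ now be the product of the compact groups attached to the $\SS'_j$, $j\in J$, and let $\overline\cK$ be the corresponding product for the adjoint groups. The homomorphism $\SS_J(\QQ)\to U(A_0)$ given by $\pi$ comes from a continuous homomorphism $\rho:\cK\to U(A_0)$. By density,
$$\rho(\alpha_{\overline g}(\kappa))=\pi(g)\rho(\kappa)\pi(g)^{-1}\qquad\text{for all }g\in N_J,\ \kappa\in\cK.$$

The image of $\cK$ in $\overline\cK$ has finite index. So there is a subgroup $L'$ of finite index in $L$ such that, for $l\in L'$, the image of $\overline l$ in $\overline\cK$ lifts to some $\kappa_l\in\cK$. For $g\in N_J$, we have $\{\overline l,\overline g\}=\kappa_l\,\alpha_{\overline g}(\kappa_l^{-1})$ in $\cK$. By \eqref{Comm},
$$\pi(lgl^{-1})=\rho(\kappa_l)\pi(g)\rho(\kappa_l)^{-1}.$$
Hence $L'$ fixes $\omega$. Moreover, for $l\in L'\cap N_J$, the operator $\rho(\kappa_l)^{-1}\pi(l)$ is central in the factor $\pi(N_J)''$, so $\pi(l)\in A_0$. As $L'\cap N_J$ has finite index in $N_J$, this factor is finite dimensional.
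\end{proof}

\begin{proof}[Proof of Theorem~\ref{Reductive}]
The orbit $O$ is finite by Lemma~\ref{FinDim}. Let $\Phi$ be the trace attached to $(J,O)$, and suppose that $\Phi$ is the average of two traces. Both vanish outside $N_J$, by $(*)$ and Lemma~\ref{Negl}. Both agree with $\Phi$ on $N_J$, by (T1). So $\Phi$ is a character.

The set $J$ consists of those $i\in I$ for which $\Ga_i$ spans a finite dimensional algebra in the GNS representation of $\Phi$. So $\Phi$ determines $J$, and then $O$ by (T1).

Conversely, let $\vfi\in\Char(N)$, and let $J$ and $\mathcal I$ be as in the proof of Proposition~\ref{AlmostPeriodic}. The trace $\vfi|_{N_J}$ is the barycenter of an ergodic measure on $\Char(N_J)$. Since $\mathcal I$ has countable dimension, almost every $\omega$ satisfies $\omega(x^*x)=0$ for all $x\in\mathcal I$. By Lemma~\ref{FinDim}, almost every $\omega$ is finite dimensional and has a finite orbit. By ergodicity, the measure is uniform on one such orbit.
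\end{proof}

\section{Proof of Theorem~\ref{Main}}\label{S:Proof}

\subsection{A vanishing result}
We identify the center $Z$ of $U$ with the center $\fz$ of $\fu$, by means of the exponential map. Let $\LL_0$ be the kernel of the action of $\LL$ on $\fu$. The induction along the ascending central series in the next proof is the usual one for nilpotent groups; see \cite{CM} and \cite[\S3]{BF}.

\begin{proposition}\label{Vanishing}
Let $\Phi\in\Tr(G)$ and write $\Phi|_Z=\widehat\mu$, for a probability measure $\mu$ on $\widehat\fz$. Let $P$ be a submodule of $\fz$ containing $\fz^L$. Assume that
\begin{itemize}
\item[(a)] almost every $\la$ is non-trivial on every line of $\fz$;
\item[(b)] $\Phi=0$ on $Z\setminus P$.
\end{itemize}
Then every element of $G\setminus L_0P$ is negligible for $\Phi$.
\end{proposition}
\begin{proof}
$\bullet$ \emph{First step.} An element $g$ which does not centralize $U$ is negligible.

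Choose $x\in U$ which does not commute with $g$. For $s\in\QQ$, set
$$x^s=\exp(s\log x),\qquad g_s=x^{-s}gx^s,\qquad c(s)=g^{-1}g_s\in U.$$
There are two cases.

Suppose that $c(1)\in Z$, say $c(1)=\exp Y$ with $0\neq Y\in\fz$. Then $c(s)=\exp(sY)$. If $y_n$ is the average of the $g_s$ over the $n$-th set $A_n$ of a F{\o}lner sequence of $\QQ$, then
$$\Phi(y_n^*y_n)=\int\Big|\frac1{|A_n|}\sum_{s\in A_n}\la(sY)\Big|^2d\mu(\la).$$
This tends to $0$ by (a). So $g$ is negligible.

Suppose that $c(1)\notin Z$. Then $\Ad(g)$ does not fix $\log x$ modulo $\fz$, so $c(s)\notin Z$ for all $s\ne0$. We have $g_t^{-1}g_s=x^{-t}c(s-t)x^t$. By Lemma~\ref{Negl}, $g$ is negligible provided that $\Phi(c(s))=0$ for all $s\ne0$.

Let $Z=Z_1\subset Z_2\subset\cdots$ be the ascending central series of $U$. If $g\in Z_{j+1}\setminus Z$, then $c(s)\in Z_j$. By induction on $j$, the two cases show that $\Phi=0$ on $U\setminus Z$. The proviso of the second case therefore holds for every $g$, and the claim is proved.

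\smallskip
$\bullet$ \emph{Second step.} The centralizer of $U$ in $G$ is $L_0Z$.

Let $lu$ centralize $U$, with $l\in L$ and $u\in U$. The automorphism of $\fu$ defined by $l$ lies in the images of both $\LL$ and $\UU$. The intersection of these images is a normal unipotent subgroup of a reductive group, hence is trivial. So $l\in L_0$ and $u\in Z$.

\smallskip
$\bullet$ \emph{Third step.} If $l\in L_0$ and $z\in Z\setminus P$, then $lz$ is negligible.

Let $\HH$ be the identity component of the centralizer of $\LL_0$ in $\LL$. It contains the connected center of $\LL$ and the simple factors which are not contained in $\LL_0$, so $\LL=\LL_0\HH$. By semi-simplicity, $\fz/P$ has no non-zero vector fixed by $\LL$, hence none fixed by $\HH$. By (Z), there are $h_n\in H$ such that the elements $z_n=h_nzh_n^{-1}$ are pairwise distinct modulo $P$. The $lz_n$ are conjugates of $lz$, and we conclude by (b) and Lemma~\ref{Negl}.
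\end{proof}

\subsection{Conclusion of the proof}
Let $\la\in\widehat\fu$, $\vfi\in\Char(L_\la)$ and $\Phi=\Phi_{(\la,\vfi)}$. All the data attached to $(\la,\vfi)$ come from the quotient $L\ltimes\exp(\fu/\fk_\la)$ of $G$. In the first three steps we may therefore assume that $\fk_\la=0$. Then $L_\la=L_0$, and $P:=\fp_\la$ is a submodule of $\fz$ containing $\fz^L$. The subgroup $L_0P\cong P\times L_0$ is normal in $G$ and is centralized by $U$.

\smallskip
$\bullet$ \emph{First step.} The function $\Phi$ is a well defined trace, and its restriction to $L_0P$ is extremal among the $G$-invariant traces.

By Lemma~\ref{Bounded}(i) and Proposition~\ref{AlmostPeriodic}(ii), the pair $(\la|_P,\vfi)$ is almost periodic, and $\Omega(\la,\vfi)$ lies in $\widehat P\times\Char(L_0)$. By (T3), the latter set is $\Char(L_0P)$. By Subsection~\ref{SS:AP}, the measure $m_{(\la,\vfi)}$ exists, is unique and ergodic, and has full support. The claim follows from (T1) and (T2).

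We denote by $m_1$ the image of $m_{(\la,\vfi)}$ in $\widehat P$.

\smallskip
$\bullet$ \emph{Second step.} We have $\Phi\in\Char(G)$.

We check the hypotheses of Proposition~\ref{Vanishing}. Condition (b) is clear. For a line $\ell\subset\fz$, the number $\mu(\ell^\perp)$ is the mean value of $\Phi$ on $\ell$. It is zero if $\ell\not\subset P$, and it equals $m_1(\ell^\perp)$ if $\ell\subset P$. By Lemma~\ref{Subspace}, the largest subspace of $P$ on which $\la'$ is trivial is, for $m_1$-almost every $\la'$, a fixed submodule $W$. As $\la|_P$ lies in the support of $m_1$, we have $W\subset\fk_\la=0$. There are only countably many lines, so (a) holds.

Suppose that $\Phi$ is the average of two traces. By Proposition~\ref{Vanishing} and Lemma~\ref{Negl}, both vanish outside $L_0P$. By the first step, both agree with $\Phi$ on $L_0P$. So both equal $\Phi$.

\smallskip
$\bullet$ \emph{Third step.} The space $\fp_\la$ is spanned by the $X\in\fu$ with $\Phi(\exp X)\ne0$.

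This span is a submodule $W$ of $P$. It contains $P^L$, on which $|\Phi|=1$. Let $W'$ be an invariant complement of $W$ in $P$. Since $\Phi$ vanishes on $W'\setminus\{0\}$, the image of $m_1$ in $\widehat{W'}$ is the Haar measure. So the orbit of the bounded character $\la|_{W'}$ is dense. By Lemmas~\ref{Bounded}(i) and~\ref{AllBounded}, we get $W'\subset P^L$. Hence $W'=0$.

\smallskip
$\bullet$ \emph{Fourth step.} Assertion (ii) of the theorem holds.

The stated conditions are clearly sufficient. Conversely, let $\la$ be arbitrary. Since $m_{(\la,\vfi)}$ has full support, $\fk_\la$ is the largest invariant subspace on which $\Phi\circ\exp=1$. So $\Phi$ determines $\fk_\la$ and $L_\la$. It determines $\fp_\la$ by the third step. By (T1), it then determines $m_{(\la,\vfi)}$ and its support $\Omega(\la,\vfi)$.

\smallskip
$\bullet$ \emph{Fifth step.} Every $\psi\in\Char(G)$ has the form $\Phi_{(\la,\vfi)}$.

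Let $\fk$ be maximal among the $\Ad(G)$-invariant subspaces of $\fu$ on which $\psi\circ\exp=1$. Passing to $G/\exp\fk$, we may assume that $\fk=0$.

By (T1) and (T2), $\psi|_Z=\widehat\mu$ for an $L$-ergodic measure $\mu$ on $\widehat\fz$. By Lemma~\ref{Subspace}, the largest subspace of $\fz$ on which $\la$ is trivial is almost everywhere a fixed submodule. We have $\psi=1$ on this submodule, so it is zero. This is condition (a) of Proposition~\ref{Vanishing}. Condition (b) holds for the submodule $P$ given by Theorem~\ref{Solenoid}. Hence $\psi$ vanishes outside $L_0P$.

By (T1)--(T3), $\psi|_{L_0P}$ is the barycenter of an $L$-ergodic measure $m$ on $\widehat P\times\Char(L_0)$. The measures $m$ and $\mu$ have the same image in $\widehat P$. We can therefore choose $\la\in\widehat\fz$ and $\vfi\in\Char(L_0)$ with the following properties:
\begin{itemize}
\item $\la$ is non-trivial on every line of $\fz$, and $B(\la)=P$;
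\item the orbit closure of $(\la|_P,\vfi)$ is the support of $m$.
\end{itemize}
Extend $\la$ to a character of $\fu$. Every non-zero ideal of $\fu$ contains a line of $\fz$, so $\fk_\la=0$. It follows that $\fp_\la=P$ and $L_\la=L_0$. Then $m$ is an invariant probability measure on $\Omega(\la,\vfi)$, so $m=m_{(\la,\vfi)}$ and $\psi=\Phi_{(\la,\vfi)}$. \qed

\section{A few examples}\label{S:Examples}

\subsection{Rational motions of the plane}
Let $G=SO_2(\QQ)\ltimes\QQ^2$. Let $\Sigma$ consist of $\infty$, $2$ and the primes congruent to $3$ modulo $4$. These are the places $v$ at which $SO_2(\QQ_v)$ is compact. A point $a\in\AA^2$ has a relatively compact orbit exactly when $a_v=0$ for all $v\notin\Sigma$. By weak approximation, $SO_2(\QQ)$ is dense in $\prod_{v\in\Sigma}SO_2(\QQ_v)$.

So $\Char(G)$ consists of the unitary characters of $SO_2(\QQ)$, of $\delta_e$, and of the functions which vanish outside $\QQ^2$ and are given there by
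$$X\mapsto\prod_{v\in\Sigma}\int_{SO_2(\QQ_v)}\mathbf e_v(\langle\kappa a_v,X\rangle)\,d\kappa,$$
for a point $a\ne0$ as above. When only $a_\infty$ is non-zero, this is a Bessel function $J_0(r\|X\|)$ with $r>0$.

\subsection{Hamilton quaternions}
Let $D=\QQ(i)+\QQ(i)j$ be the algebra of rational Hamilton quaternions, and let $D_2=D\otimes\QQ_2$. By Theorem~\ref{Simple} and Subsection~\ref{SS:MP}, the characters of $SL_1(D)$ are the two characters of $\{\pm1\}$, extended by zero, and the restrictions of the normalized irreducible characters of the compact group $SU(2)\times SL_1(D_2)$.

\subsection{A character which is not a product}
Let $L$ be the group of unitary $2\times2$ matrices over $\QQ(i)$, acting on $\fu=\QQ(i)$ through the determinant. The kernel of this action is $SL_1(D)$. Let $\la$ have a non-zero lift $a$ which is supported at the place $2$. Then $\fk_\la=0$, $\fp_\la=\fu$ and $L_\la=SL_1(D)$. The residue field of $D_2$ is $\mathbf F_4$, and reduction gives a character $\vfi$ of order $3$ of $SL_1(D)$.

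For $u=z/\overline z$, the matrix $\mathrm{diag}(u,1)$ acts on $SL_1(D)$ as conjugation by $z$. It maps $\vfi$ to $\vfi^{\epsilon(u)}$, where $\epsilon(u)=1$ if $z$ has even valuation at $1+i$, and $\epsilon(u)=-1$ otherwise. Equivalently, $\epsilon(u)=1$ if and only if $u\equiv1\bmod2$. Therefore
$$\Omega(\la,\vfi)=\{(ua,\vfi^{\epsilon(u)})\mid u\in\QQ_2(i),\ u\overline u=1\}.$$
This is the graph of a non-constant function, so $m_{(\la,\vfi)}$ is not a product measure. By (T1), $\Phi_{(\la,\vfi)}$ is not the product of a function on $L_\la$ and a function on $\fp_\la$.

\subsection{A split torus}
Let $L=\QQ^\times$ act on $\fu=\QQ^2$ by $t(x,y)=(tx,t^{-1}y)$. No non-trivial character of a submodule is bounded. So every $\la$ which is non-trivial on both axes gives the character $\delta_e$ of $L\ltimes\QQ^2$.

Almost every such $\la$, for the Haar measure, has a dense orbit. But the orbit of $\la(x,y)=e^{2\pi i(x+y)}$ is not dense: a point of its closure is either continuous for the real topology or trivial on one of the axes. So the parametrization by quasi-orbits in \cite[Theorem 1.1(ii)]{BF} does not extend to this group.

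\end{document}
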